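\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{question}{Question}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}

\title{Approximate lattices from positive density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An approximate lattice is a subset of a locally compact group that is discrete, almost closed under multiplication, and of finite co-volume. By a theorem of Hrushovski, in a simple Lie group such a set is commensurable with a lattice or with a model set built from a number field.

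We show that in simple Lie groups these three axioms can be traded for a count. Let $\Lambda$ be any symmetric set of positive upper density that lies in no proper parabolic subgroup. Then a power $\Lambda^k$, with $k$ depending only on the group, is either dense or an approximate lattice. No discreteness, small doubling or invariant measure is assumed, and no vanishing density suffices. We deduce an arithmeticity criterion for finite sets of matrices in higher rank. We also prove a non-commutative form of Bohr's theorem: almost periodic functions on a simple Lie group come from cut-and-project schemes.
\end{abstract}

\maketitle

\section{Introduction}

Call a subset $\Lambda$ of a group \emph{symmetric} if $e\in\Lambda=\Lambda^{-1}$, and an \emph{approximate subgroup} if in addition finitely many left translates of $\Lambda$ cover $\Lambda^2$. An approximate subgroup of a locally compact group $G$ is an \emph{approximate lattice} if it is uniformly discrete and $\Lambda\mathcal F=G$ for a Borel set $\mathcal F$ of finite Haar measure. The basic examples come from \emph{cut-and-project schemes} $(G,H,\Gamma)$, in which $H$ is locally compact and $\Gamma$ is a lattice of $G\times H$ that projects injectively to $G$ and densely to $H$. Each relatively compact symmetric neighbourhood of the identity $W\subset H$ gives a \emph{model set}, the projection to $G$ of $\Gamma\cap(G\times W)$.

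Meyer \cite{Mey} proved that in abelian groups all approximate lattices arise in this way up to commensurability. Bj\"orklund and Hartnick \cite{BH} began the non-commutative theory. In semi-simple groups, Machado \cite{MacRank} and Hrushovski \cite{Hru} showed that approximate lattices obey Margulis' arithmeticity theorem. These works use different notions of finite co-volume, which Machado compared in \cite{MacDef}. All the definitions there start from a set already known to be a discrete approximate subgroup. All of them also ask for a global form of largeness, namely a fundamental domain or a suitable measure on the hull.

Inverse theorems in additive combinatorics start from much less: a set about which one knows only its size. We prove such a theorem for simple Lie groups. Throughout, $m$ is a Haar measure and \emph{bounded} means relatively compact.

\begin{definition}\label{Def: density}
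A subset $X\subset G$ has \emph{positive upper density} if there is a bounded open set $C\subset G$ such that
$$\limsup_{g\to\infty}\ m(Cg\cap XC)>0.$$
\end{definition}

This is implied by the usual notions of density (Lemma \ref{Lem: spheres}). For instance, let $B_R$ be the set of elements that move the base point of the symmetric space by at most $R$. A uniformly discrete set $X$ has positive upper density as soon as
$$\limsup_{R\to\infty}\frac{|X\cap B_R|}{m(B_R)}>0.$$
Such a set may miss most directions and may live on an arbitrarily sparse sequence of spheres. Our main result is:

\begin{theorem}\label{Thm: main}
Let $G$ be a connected non-compact simple Lie group with trivial centre and real rank $r$. There is an integer $k=k(G)$ such that every symmetric set $\Lambda\subset G$ of positive upper density satisfies exactly one of the following:
\begin{enumerate}
\item $\Lambda$ is contained in a proper parabolic subgroup;
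\item $\Lambda^k$ is dense in $G$;
\item $\Lambda^{12r+6}$ is an approximate lattice.
\end{enumerate}
\end{theorem}

For a set $X$ that is not symmetric, one applies the theorem to $X^{-1}X$. Theorem \ref{Thm: semi-simple} below treats semi-simple groups. Together with Hrushovski's classification (Theorem \ref{Thm: Hrushovski}) we obtain:

\begin{corollary}\label{Cor: arithmetic}
Let $\Lambda\subset G$ be symmetric, of positive upper density, and contained in no proper parabolic subgroup. If $\Lambda^k$ misses some non-empty open set, then $\Lambda^{12r+6}$ is commensurable with a lattice or with an arithmetic model set. When $r\geq2$ the latter always holds.
\end{corollary}

Let us compare with the commutative case. There, the theorems of Bogolyubov and F{\o}lner \cite{Fol} find Bohr sets in sumsets of large sets, and Lagarias \cite{Lag} weakened Meyer's axioms to a discreteness condition on the difference set. But there is no dichotomy. The set $\{0\}\cup\{n+1/n:n\in\mathbb Z\setminus\{0\}\}$ is relatively dense in $\mathbb R$, and its iterated sumsets are neither dense nor uniformly discrete. In non-amenable groups, Bj\"orklund \cite{Bjo} studied products of sets of positive spherical density in free groups. The growth of sets that are already approximate subgroups was raised in \cite[\S1]{Hru} and is the subject of \cite{SY, Wea}. We know of no published result like Theorem \ref{Thm: main}, even for relatively dense subsets of $\PSL_2(\mathbb R)$.

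The density hypothesis is sharp, and $k$ has to grow with $G$ (\S\ref{Sec: examples}). We have not tried to optimise the exponents.

The proof has two halves. The first deals with sets whose small powers are discrete.

\begin{theorem}\label{Thm: discrete}
Let $G$ be a connected semi-simple Lie group with trivial centre, no compact factor and real rank $r$. Let $\Lambda\subset G$ be symmetric and of positive upper density. If $\Lambda^{18r+10}$ is uniformly discrete, then $\Lambda^{12r+6}$ is an approximate lattice.
\end{theorem}

When $G$ has several simple factors, $g\to\infty$ in Definition \ref{Def: density} means that $g$ tends to infinity in each of them. For a discrete \emph{subgroup} $\Gamma$, Theorem \ref{Thm: discrete} is the Howe--Moore theorem \cite{HM} applied to $L^2(\Gamma\backslash G)$. A set has no quotient and no such representation. We instead run Mautner's argument on random translates of $\Lambda$, and show that each use of it costs a bounded number of multiplications by $\Lambda$ and \emph{no loss in density} (Lemma \ref{Lem: Mautner}). This is why the exponents do not depend on the density.

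Theorem \ref{Thm: discrete} already has content inside a lattice $\Gamma$. If $X\subset\Gamma$ has positive upper density, it shows that finitely many translates of $(X^{-1}X)^{12r+6}$ cover $\Gamma$.

The second half shows that a single sequence of small elements in a power of $\Lambda$ forces a bounded power to be dense. It uses the polynomial drift of unipotent flows, an idea that we take from Margulis' work on the Oppenheim conjecture \cite{MarOpp}.

\subsection{Finite sets}
The method needs density at only one scale, so it applies to finite sets.

\begin{theorem}\label{Thm: finite}
Let $G$ be as in Theorem \ref{Thm: main} with $r\geq2$. For every $\delta>0$ and every neighbourhood of the identity $V$ there is $R_0$ with the following property. If $R\geq R_0$ and a symmetric set $X\subset B_R$ satisfies
$$|X|\geq\delta\, m(B_R)\qquad\text{and}\qquad X^{72r+40}\cap V=\{e\},$$
then the group generated by $X$ contains an arithmetic subgroup of $G$.
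\end{theorem}

Here an arithmetic subgroup is the projection to $G$ of a lattice in an arithmetic cut-and-project scheme (\S\ref{Subsec: app lattices}). It need not be discrete. Our $R_0$ is not effective.

\subsection{Almost periodic functions}
Bohr called a function on $\mathbb R$ almost periodic when its $\epsilon$-almost periods are relatively dense for all $\epsilon>0$. On a non-compact simple Lie group, von Neumann's generalisation of this notion yields only the constants. Bohr's own definition turns out to yield automorphic functions. Say that $f$ is \emph{uniformly continuous} if $\sup_x|f(xg)-f(x)|\to0$ as $g\to e$, and put
$$\Lambda_\epsilon(f):=\{g\in G:\ \sup_{x\in G}|f(gx)-f(x)|\leq\epsilon\}.$$

\begin{theorem}\label{Thm: Bohr}
Let $G$ be as in Theorem \ref{Thm: main} and let $f:G\to\mathbb C$ be bounded, uniformly continuous and non-constant. The following are equivalent:
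\begin{enumerate}
\item for every $\epsilon>0$, the set $\Lambda_\epsilon(f)$ has positive upper density and lies in no proper parabolic subgroup;
\item there are a cut-and-project scheme $(G,H,\Gamma)$ and a bounded uniformly continuous left $\Gamma$-invariant function $F$ on $G\times H$ such that $f(g)=F(g,e)$.
\end{enumerate}
\end{theorem}

The closest earlier results are the rigidity theorems of Zimmer \cite{Zim} and Meigniez--Nozawa \cite{MN} for foliations with locally symmetric leaves. There the transverse group $H$ is part of the data, whereas here it has to be found.

\subsection{Outline of the paper}
We gather background in \S\ref{Sec: prelim}. In \S\ref{Sec: hull} we turn density into a measure on the hull that is invariant under a unipotent group. Theorem \ref{Thm: discrete} is proved in \S\ref{Sec: Mautner} and Theorem \ref{Thm: main} in \S\ref{Sec: drift}. Theorems \ref{Thm: finite} and \ref{Thm: Bohr} occupy \S\ref{Sec: finite} and \S\ref{Sec: Bohr}. We end in \S\ref{Sec: examples} with the examples showing sharpness.

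\section{Preliminaries}\label{Sec: prelim}

\subsection{Semi-simple groups}
From now on $G$ is as in Theorem \ref{Thm: discrete}, with Lie algebra $\mathfrak g$ of dimension $d$. We view $G$ as a closed subgroup of $\SL(\mathfrak g)$, and the Zariski topology is the real one. Fix an Iwasawa decomposition $G=KAN$, where $K$ is the stabiliser of the base point. Let $A^+$ be the closed positive chamber, $M$ the centraliser of $A$ in $K$, and $P=MAN$. The opposite groups are $N^-$ and $P^-$.

For a set $\theta$ of simple restricted roots, let $\Phi_\theta$ be the set of positive roots in which some element of $\theta$ occurs. Let $U_\theta\subset N$ and $U_\theta^-\subset N^-$ be the corresponding unipotent groups. They are normalised by $P$ and $P^-$ respectively. Any sequence $a_n\in A^+$ has a subsequence along which each simple root is bounded or tends to infinity. If $\theta$ is the set of roots of the second kind, we say that the subsequence has \emph{type} $\theta$. Then
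\begin{equation}\label{Eq: contraction}
a_n^{-1}ua_n\to e\quad(u\in U_\theta),\qquad a_nua_n^{-1}\to e\quad(u\in U_\theta^-).
\end{equation}

\subsection{Approximate lattices}\label{Subsec: app lattices}
A set $X$ is \emph{uniformly discrete} if $e$ is isolated in $X^{-1}X$. Two symmetric sets are \emph{commensurable} if each is covered by finitely many left translates of the other. The following facts hold in every second countable locally compact group, see \cite[App. A]{Hru} and \cite[\S\S2, 3, 8]{MacDef}.

\begin{lemma}\label{Lem: facts}
\begin{enumerate}
\item The powers of a uniformly discrete approximate subgroup are uniformly discrete. A symmetric set that is commensurable with an approximate lattice $\Lambda$ and contained in a power of $\Lambda$ is an approximate lattice.
\item Two nested approximate lattices are commensurable.
\item A group that contains an approximate lattice is unimodular.
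\item Model sets are approximate lattices.
\item If each of $Y_1,\dots,Y_n$ has finitely many left translates covering $X$, then so does $Y_1^{-1}Y_1\cap\dots\cap Y_n^{-1}Y_n$.
\end{enumerate}
\end{lemma}

Suppose that $G$ is simple. Let $\mathbb K$ be a number field with ring of integers $\mathcal O$, let $v$ be an archimedean place, and let $\mathbf G$ be an adjoint absolutely simple $\mathbb K$-group with an isomorphism $G\simeq\mathbf G(\mathbb K_v)^0$. Let $H$ be the product of the connected groups $\mathbf G(\mathbb K_w)^0$ over the other archimedean places. Any finite index subgroup $\Delta$ of $\mathbf G(\mathcal O)\cap(G\times H)$ gives a cut-and-project scheme $(G,H,\Delta)$. We call its model sets \emph{arithmetic}, and we call the projection of $\Delta$ an \emph{arithmetic subgroup} of $G$. Both classes are stable under conjugation.

\begin{theorem}[Hrushovski, {\cite[Thm. 7.4]{Hru}}]\label{Thm: Hrushovski}
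If $G$ is simple, every approximate lattice of $G$ is commensurable with a lattice or with an arithmetic model set.
\end{theorem}

When $r\geq2$, the first case is contained in the second by Margulis' arithmeticity theorem \cite{Mar}.

\subsection{Upper density}
Positive upper density is preserved by left translations. By Fubini's theorem it also passes to the quotient of $G$ by a simple factor.

\begin{lemma}\label{Lem: spheres}
Let $\mu_n$ be left $K$-invariant probability measures on $G$ whose projections to each simple factor tend to $0$ on compact sets. Let $X_n\subset G$, and suppose that $\inf_n\mu_n(X_nC)>0$ for some bounded open set $C$. Then there are a bounded open set $C'$ and $g_n\to\infty$ with $\inf_n m(C'g_n\cap X_nC')>0$.
\end{lemma}

\begin{proof}
Let $m_K$ be the Haar probability measure of $K$. Since
$$\mu_n(X_nC)=\int m_K\{c\in K:cg\in X_nC\}\,d\mu_n(g),$$
the integrand is at least some $\delta>0$ on a set of $\mu_n$-measure at least $\delta$. We can pick $g_n$ in this set so that $g_n\to\infty$. Write $g_n=c_na_nc_n'$ with $c_n,c_n'\in K$ and $a_n\in A^+$. Then $K_n:=\{c\in K:ca_n\in X_nCK\}$ has measure at least $\delta$.

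Let $Q$ be a compact neighbourhood of the identity in $AN$. The set $Q':=\bigcup_{a\in A^+}a^{-1}Qa$ is bounded, and
$$K_nQa_nc_n'\subset KQKg_n\cap X_nCKQ'K.$$
In Iwasawa coordinates $m$ is a product measure, so the left-hand side has measure at least $\delta\,m(KQ)$.
\end{proof}

The lemma applies to the normalised restrictions of $m$ to the balls $B_R$. Since $m(B_{R+1})\leq \mathrm{const}\cdot m(B_R)$ for $R\geq1$, its hypothesis holds whenever $R_n\to\infty$, $|X_n\cap B_{R_n}|\geq\delta\, m(B_{R_n})$ and $X_n^{-1}X_n\cap V=\{e\}$ for a fixed neighbourhood of the identity $V$.

\begin{lemma}\label{Lem: Borel}
\begin{enumerate}
\item An approximate lattice of $G$ has positive upper density and lies in no proper parabolic subgroup.
\item If $G$ is simple, a set with these two properties generates a Zariski-dense subgroup.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\Lambda\mathcal F=G$ with $m(\mathcal F)<\infty$. Choose a bounded open neighbourhood of the identity $C_0$ whose translates $\lambda C_0$, $\lambda\in\Lambda$, are disjoint. Choose a bounded open set $C\supset C_0$ with $m(\mathcal F\setminus C)\leq m(C_0)/2$. For all $g\in G$,
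$$m(C_0g\setminus\Lambda C)\leq\sum_{\lambda\in\Lambda}m\big(\lambda^{-1}C_0g\cap(\mathcal F\setminus C)\big)\leq m(C_0)/2.$$
So $\Lambda$ has positive upper density.

Suppose that $\Lambda$ lies in a parabolic subgroup $Q$. The measure $m$ is the image of a left Haar measure of $Q\times K$ under multiplication. So for some $c\in K$ the set $\mathcal F c^{-1}\cap Q$ has finite left Haar measure in $Q$, and $\Lambda$ is an approximate lattice of $Q$. Then $Q$ is unimodular, which forces $Q=G$.

(2) Let $L$ be the intersection with $G$ of the Zariski closure of the group generated, and suppose that $L\neq G$. The normaliser of a non-trivial unipotent subgroup lies in a proper parabolic subgroup \cite{BT}. So $L$ is reductive, hence unimodular. By the Borel density theorem, $L^2(L\backslash G)$ has no non-zero invariant vector. The function $g\mapsto m(Cg\cap LC)$ is a matrix coefficient of this representation, so it tends to $0$ by \cite{HM}. This contradicts positive upper density.
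\end{proof}

\subsection{Chabauty space and intensities}
Let $\mathcal C(G)$ be the compact metrisable space of closed subsets of $G$ with the Chabauty--Fell topology. The group $G$ acts on it by left translations. The sets $Y$ that meet a given open (resp. compact) set form an open (resp. closed) subset. The \emph{extended hull} of a closed set $X$ is the compact invariant set
$$\Omega_X^{ext}:=\{Y\in\mathcal C(G):Y^{-1}Y\subset\overline{X^{-1}X}\}.$$

For an open neighbourhood of the identity $V$, let $\mathcal C_V$ be the compact invariant set of all $Y$ with $Y^{-1}Y\cap V\subset\{e\}$. On $\mathcal C_V$ the periodization $Y\mapsto\sum_{y\in Y}\phi(y)$ of any $\phi\in C_c(G)$ is continuous, see \cite[\S5]{MacDef}. In particular $|Y\cap Q|$ is bounded on $\mathcal C_V$ for each compact set $Q$.

The \emph{intensity} of a probability measure $\nu$ on $\mathcal C_V$ is the Radon measure $E\mapsto\int|Y\cap E|\,d\nu(Y)$. It depends affinely, continuously and equivariantly on $\nu$. We call it \emph{bounded} if it has a density $I\in L^\infty(G,m)$, and we then identify it with $I$.

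\section{Unipotent-invariant measures on the hull}\label{Sec: hull}

Enlarging $C$ in Definition \ref{Def: density}, we always assume that $C=C^{-1}=KCK$. For a closed set $X$, let $\nu_X$ be the law of $xX$, where $x$ is uniformly distributed in $C$. If $X$ is symmetric and uniformly discrete, then $\nu_X$ has the bounded intensity
\begin{equation}\label{Eq: intensity}
b\longmapsto |bX\cap C|/m(C).
\end{equation}

\begin{proposition}\label{Prop: measure}
Let $X_n$ be closed symmetric sets and let $g_n\to\infty$ be such that $m(Cg_n\cap X_nC)\geq\delta>0$. After passing to a subsequence, there is a sequence $a_n\in A^+$, of a type $\theta$ that meets every simple factor, such that:
\begin{enumerate}
\item every limit point of $a_n\nu_{X_n}$ gives mass at least $\delta/m(C)$ to $\{Y:Y\cap\overline C\neq\emptyset\}$;
\item for any closed sets $X_n'$, every limit point of $a_n\nu_{X_n'}$ is $MU_\theta$-invariant.
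\end{enumerate}
\end{proposition}

\begin{proof}
Choose $a_n\in A^+$ with $g_n\in Ka_n^{-1}K$, and pass to a subsequence of some type $\theta$. As $g_n\to\infty$, the set $\theta$ meets every simple factor.

We have $m(Ca_n^{-1}\cap X_nC)\geq\delta$. Taking inverses gives $m(a_nC\cap CX_n)\geq\delta$. So $a_nxX_n$ meets $C$ with probability at least $\delta/m(C)$, and (1) follows.

The group $M$ preserves $\nu_{X_n'}$ and commutes with $a_n$. For $u\in U_\theta$, the total variation distance between $ua_n\nu_{X_n'}$ and $a_n\nu_{X_n'}$ is at most $m(a_n^{-1}ua_nC\,\triangle\, C)/m(C)$. This tends to $0$ by \eqref{Eq: contraction}, which proves (2).
\end{proof}

\section{A Mautner phenomenon for product sets}\label{Sec: Mautner}

In this section, inclusions and invariance of Borel subsets of $G$ of positive measure are understood up to Haar null sets. For Borel sets $E$ and $E'$, the set of $g$ with $gE\subset E'$ is closed, because translations are continuous in $L^1_{loc}(G)$.

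Given a closed subgroup $L\subset G$, define
$$L^\sharp:=\bigcap_V\overline{LVL},$$
where $V$ runs through the neighbourhoods of the identity. Mautner's lemma says that in a unitary representation, a vector fixed by $L$ is fixed by $L^\sharp$. Here is its substitute.

\begin{lemma}\label{Lem: Mautner}
Let $\nu$ be an $L$-invariant probability measure on some $\mathcal C_V$ with bounded intensity $I$. Let $\Xi$ be a countable set such that $Y^{-1}Y\subset\Xi$ almost surely. Let $E$ be a left $L$-invariant Borel set on which $I>0$. Then
$$sE\subset E\,\Xi\qquad\text{for all }s\in L^\sharp.$$
\end{lemma}

\begin{proof}
For $g\in G$ put
$$\Omega_g:=\{Y:gY\cap E\neq\emptyset\},\qquad\psi(g):=\nu(\Omega_e\setminus\Omega_g).$$
Since the intensity is absolutely continuous, $Y$ almost surely misses any given null set. So for $l\in L$ we have $\Omega_{lg}=\Omega_g$ up to a $\nu$-null set. Also $\Omega_{gl}=l^{-1}\Omega_g$. Hence $\Omega_e$ is $L$-invariant and $\psi$ is constant on double cosets $LgL$.

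We claim that $\psi(g)\to0$ as $g\to e$. Given $\epsilon>0$, choose a compact set $Q$ such that the sets $Y\in\Omega_e$ that miss $E\cap Q$ have measure at most $\epsilon$. Then
$$\psi(g)\leq\epsilon+\int_{(E\cap Q)\setminus g^{-1}E}I\,dm,$$
and the integral tends to $0$ as $g\to e$. This proves the claim. It follows that every $s\in L^\sharp$ is the limit of a sequence $s_n$ with $\psi(s_n)\to0$.

Now let $Y\in\Omega_g$, say $gy_0\in E$ with $y_0\in Y$. For every $y\in Y$ we have $gy=gy_0\cdot y_0^{-1}y\in E\Xi$. So a set $Y$ that meets $E\setminus g^{-1}E\Xi$ lies in $\Omega_e\setminus\Omega_g$. Let $Q$ be any compact set and let $n_Q$ be a bound for $|Y\cap Q|$. We obtain
$$\int_{(E\cap Q)\setminus g^{-1}E\Xi}I\,dm\leq n_Q\,\psi(g).$$
The left-hand side is continuous in $g$, so it vanishes at $g=s$. As $I>0$ on $E$ and $Q$ is arbitrary, $E\subset s^{-1}E\Xi$.
\end{proof}

We will apply this lemma to two groups.

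\begin{lemma}\label{Lem: sharp}
We have $P^\sharp=G$. If $\theta$ meets every simple factor, then the closure of $(U_\theta^\sharp)^r$ contains $AN$.
\end{lemma}

\begin{proof}
Every neighbourhood of the identity meets the dense open Bruhat cell, so $P^\sharp=G$.

Let $\alpha\in\Phi_\theta$ have coroot $H_\alpha$. There is a homomorphism $\SL_2(\mathbb R)\to G$ that sends the upper unipotent matrices into $U_\theta$ and the positive diagonal matrices onto $\exp(\mathbb RH_\alpha)$. Letting $\epsilon\to0$ in
\begin{equation}\label{Eq: SL2}
\begin{pmatrix}1&(t-1)/\epsilon\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\ \epsilon&1\end{pmatrix}
\begin{pmatrix}1&(t^{-1}-1)/\epsilon\\0&1\end{pmatrix}
=\begin{pmatrix}t&0\\ \epsilon&t^{-1}\end{pmatrix}
\end{equation}
gives $\exp(\mathbb RH_\alpha)\subset U_\theta^\sharp$.

The sum of the simple roots along a path of the Dynkin diagram is a root. Taking paths that start in $\theta$, we see that $\Phi_\theta$ spans the dual of the Lie algebra of $A$. Hence $A\subset(U_\theta^\sharp)^r$. Finally, $N$ normalises $U_\theta^\sharp$, and for regular $a\in A$ the $N$-conjugates of $a$ fill $aN$.
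\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: discrete}]
Put $q:=6r+3$ and $J:=3q+1=18r+10$. We follow all the powers $\Lambda,\dots,\Lambda^J$ at once. Let $\mathcal N$ be the closed convex hull of the diagonal $G$-orbit of $(\nu_{\Lambda^j})_{1\leq j\leq J}$. It is a compact convex $G$-space, and for $(\nu_j)\in\mathcal N$ the measure $\nu_j$ is supported on $\Omega^{ext}_{\Lambda^j}$. For $j\leq q$ the set $\Lambda^{2j}$ is closed and countable, so $Y^{-1}Y\subset\Lambda^{2j}$ holds $\nu_j$-almost surely.

There is a constant $D$ such that the intensities $I_j$ of any element of $\mathcal N$ satisfy $I_j\leq D$ and
\begin{equation}\label{Eq: packing}
\sum_{f\in F}I_j(bf)\leq I_{i+j}(b)\quad\text{for almost every }b.
\end{equation}
Here $i+j\leq J$, and $F\subset\Lambda^i$ is any finite set whose translates $f\Lambda^j$ are disjoint. Indeed, by \eqref{Eq: intensity} these inequalities hold for $(\nu_{\Lambda^j})$. They are preserved by left translations, convex combinations and weak limits. Taking singletons for $F$, we get for any Borel set $E$ and any $c>0$:
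\begin{equation}\label{Eq: spread}
I_j\geq c\text{ on }E\quad\Longrightarrow\quad I_{i+j}\geq c\text{ on }E\Lambda^i.
\end{equation}

\emph{From $U_\theta$ to $P$.} Proposition \ref{Prop: measure} gives an $MU_\theta$-invariant element $(\nu_j)$ of $\mathcal N$ with $I_1\neq0$. Fix $c>0$ such that $E_0:=\{I_1\geq c\}$ has positive measure. This set is $MU_\theta$-invariant. By Lemma \ref{Lem: Mautner}, $sE_0\subset E_0\Lambda^2$ for $s\in U_\theta^\sharp$.

Left and right multiplications commute, so this inclusion can be iterated: $sE_0\subset E_0\Lambda^{2r}$ for $s\in(U_\theta^\sharp)^r$. By Lemma \ref{Lem: sharp} and $M$-invariance, the same holds for all $s\in P$. Let $E_1$ be the union of the sets $sE_0$ over a countable dense subgroup of $P$. Then $E_1$ is $P$-invariant and contained in $E_0\Lambda^{2r}$. So $I_{2r+1}\geq c$ on $E_1$ by \eqref{Eq: spread}.

\emph{From $P$ to $G$.} The elements of $\mathcal N$ with $I_{2r+1}\geq c$ on $E_1$ form a non-empty compact convex $P$-invariant set. As $P$ is amenable, it fixes one of them, say $(\nu_j')$ with intensities $I_j'$. Apply Lemma \ref{Lem: Mautner} to $\nu'_{2r+1}$ and $L=P$. Since $P^\sharp=G$, we find $gE_1\subset E_1\Lambda^{4r+2}$ for every $g\in G$. So $E_1\Lambda^{4r+2}$ is co-null, and \eqref{Eq: spread} gives
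\begin{equation}\label{Eq: lower}
I_q'\geq c\quad\text{almost everywhere on }G.
\end{equation}

\emph{Small doubling.} Let $F\subset\Lambda^{2q+1}$ be finite, with disjoint translates $f\Lambda^q$. By \eqref{Eq: packing} and \eqref{Eq: lower}, $|F|\leq D/c$. Taking $F$ maximal, as in Ruzsa's covering lemma, we obtain
\begin{equation}\label{Eq: Ruzsa}
\Lambda^{2q+1}\subset F\Lambda^{2q}\quad\text{with }F\subset\Lambda^{2q+1}\text{ finite.}
\end{equation}
Hence $\Lambda^{4q}\subset F^{2q}\Lambda^{2q}$, and $\Lambda^{2q}$ is a uniformly discrete approximate subgroup.

\emph{Finite co-volume.} We argue as in \cite[Prop. 5.4]{MacDef}. Choose a non-empty open set $W$ with $W^{-1}W\cap\Lambda^{2q}=\{e\}$, and write $G=\bigcup_nh_nW$. Put
$$\mathcal F_n:=h_nW\setminus\bigcup_{l<n}\mathcal F_l\Lambda^{2q},\qquad\mathcal F:=\bigcup_n\mathcal F_n.$$
Then every point of $G$ lies in $\mathcal F\Lambda^{2q}$, and $\mathcal F^{-1}\mathcal F\cap\Lambda^{2q}=\{e\}$. So $|Y\cap\mathcal F|\leq1$ holds $\nu_q'$-almost surely, and \eqref{Eq: lower} gives $m(\mathcal F)\leq1/c$. Since $\Lambda^{2q}\mathcal F^{-1}=G$ and $G$ is unimodular, $\Lambda^{2q}$ is an approximate lattice.
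\end{proof}

This lets us place density among the known definitions. Recall from \cite{BH} that a probability measure on $G$ is \emph{admissible} if it is absolutely continuous and its support generates $G$ as a semi-group. A uniformly discrete approximate subgroup is a \emph{BH-approximate lattice} if, for each admissible $\mu$, its orbit closure carries a $\mu$-stationary probability measure giving no mass to $\emptyset$.

\begin{corollary}
For a uniformly discrete approximate subgroup $\Lambda\subset G$ the following are equivalent: being an approximate lattice, being a BH-approximate lattice, and having positive upper density.
\end{corollary}

\begin{proof}
The first property implies the second by \cite[Thm. 1.1(3)]{MacDef}. The third implies the first by Theorem \ref{Thm: discrete} and Lemma \ref{Lem: facts}(1).

Assume the second. Let $\mu$ be admissible, symmetric and bi-$K$-invariant, and let $\nu$ be a stationary measure as above. For a large symmetric bounded open set $C$ and all $n$,
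$$\int\mu^{*n}(YC)\,d\nu(Y)=\nu\{Y:Y\cap C\neq\emptyset\}>0.$$
By Fatou's lemma, $\limsup\mu^{*n}(YC)>0$ for some $Y\in\Omega_\Lambda^{ext}$. The measures $\mu^{*n}$ escape to infinity in each factor, so $Y$ has positive upper density by Lemma \ref{Lem: spheres}. A translate of $Y$ lies in $\Lambda^2$, and $\Lambda^2\subset\Lambda F$ for some finite $F$. So $\Lambda$ has positive upper density.
\end{proof}

\section{Unipotent drift and dense powers}\label{Sec: drift}

We now treat the case where a small power of $\Lambda$ is not uniformly discrete. Zariski density will be used through the following remark. If $\Lambda$ is symmetric and generates a Zariski-dense subgroup, then
\begin{equation}\label{Eq: span}
\Ad(\Lambda^d)Z\text{ spans the ideal generated by }Z,\quad\text{for all }Z\in\mathfrak g.
\end{equation}
Indeed, the spans of the sets $\Ad(\Lambda^i)Z$ increase strictly until they become invariant.

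\begin{lemma}\label{Lem: shadow}
Let $\Lambda$ be symmetric and of positive upper density. There is a unipotent one-parameter subgroup $v_t=\exp(tZ)$, non-trivial in each simple factor, with the following property. For every open set $V\ni e$, all $0<\alpha<\beta$ and all large enough $T$, there is $t\in[\alpha T,\beta T]$ such that $v_tV$ meets $\overline{\Lambda^2}$.
\end{lemma}

\begin{proof}
Proposition \ref{Prop: measure} gives a $U_\theta$-invariant probability measure on $\Omega^{ext}_{\overline\Lambda}$ that is not the Dirac mass at $\emptyset$. Let $(u_t)\subset U_\theta$ be a one-parameter subgroup that is non-trivial in each simple factor. Take a $(u_t)$-ergodic component $\nu$ with $\nu(\{\emptyset\})=0$. By Birkhoff's theorem there is $Y\neq\emptyset$ in the support of $\nu$ whose orbit $(u_{-t}Y)_{t\geq0}$ equidistributes towards $\nu$. Fix $y\in Y$ and put $v_t:=y^{-1}u_ty$.

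The set $O:=\{Y':Y'\cap yV\neq\emptyset\}$ is an open neighbourhood of $Y$, so $\nu(O)>0$. The orbit segments indexed by $[\alpha T,\beta T]$ also equidistribute. So for large $T$ there is $t\in[\alpha T,\beta T]$ with $u_{-t}Y\in O$. This means that $u_tyw\in Y$ for some $w\in V$. Then $v_tw\in Y^{-1}Y\subset\overline{\Lambda^2}$.
\end{proof}

\begin{proposition}\label{Prop: drift}
Let $\Lambda$ be symmetric, of positive upper density, and generating a Zariski-dense subgroup. If $\Lambda^J$ is not uniformly discrete, then $\overline{\Lambda^{4J+4d+8}}$ contains an unbounded one-parameter subgroup.
\end{proposition}

\begin{proof}
Let $v_t=\exp(tZ)$ be as in Lemma \ref{Lem: shadow}, and take $g_n\in\Lambda^{2J}\setminus\{e\}$ with $g_n\to e$. By \eqref{Eq: span}, $\mathfrak g$ has a basis of vectors $\Ad(\lambda)Z$ with $\lambda\in\Lambda^d$. Each $g_n$ moves one of these vectors, and after passing to a subsequence they all move the same one. The elements $h_n:=\lambda^{-1}g_n\lambda\in\Lambda^{2J+2d}$ then tend to $e$ and do not centralise $(v_t)$.

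So $p_n(t):=v_{-t}h_nv_t$ is a non-constant matrix-valued polynomial of degree at most $2d$, and $p_n\to e$ locally uniformly. Choose $T_n\to\infty$ with $\max_{[0,T_n]}\|p_n-e\|=1$. After passing to a subsequence, $p_n(T_n\,\cdot)$ converges locally uniformly to a non-constant polynomial $p:\mathbb R\to G$.

Fix $s>0$ and a compact neighbourhood of the identity $V$. By Lemma \ref{Lem: shadow} there are $t_n$ with $t_n/T_n\to s$ and $w_n\in V$ such that $v_{t_n}w_n\in\overline{\Lambda^2}$. Hence
$$w_n^{-1}p_n(t_n)w_n\in S:=\overline{\Lambda^{2J+2d+4}}.$$
In the limit, $w^{-1}p(s)w\in S$ for some $w\in V$. Shrinking $V$, we get $p(s)\in S$ for all $s>0$.

We pass from this curve to a subgroup as in Shah's work \cite{Sha}. As $\det p=1$, the map $\xi:=p^{-1}p'$ is a non-zero polynomial with values in $\mathfrak g$. Let $t^\ell Z'$ be its leading term, and put
$$\sigma_t(s):=p(t)^{-1}p(t+st^{-\ell}).$$
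Then $\sigma_t(0)=e$, and as $t\to+\infty$ we have
$$\sigma_t(s)^{-1}\sigma_t'(s)=t^{-\ell}\xi(t+st^{-\ell})\longrightarrow Z'$$
locally uniformly in $s$. So $\sigma_t(s)\to\exp(sZ')$, and $\exp(\mathbb RZ')\subset\overline{S^{-1}S}$. Being a limit of polynomials of bounded degree, $s\mapsto\exp(sZ')$ is a polynomial. It is non-constant, hence unbounded.
\end{proof}

Conjugates of this subgroup will produce a neighbourhood of the identity, but we have no control on its size. The next lemma shows that the size does not matter.

\begin{lemma}\label{Lem: generation}
There is $k_1=k_1(G)$ such that, for every unbounded symmetric neighbourhood of the identity $T\subset G$, the set $\overline{T^{k_1}}$ contains a simple factor of $G$.
\end{lemma}

\begin{proof}
We first check that for $\theta\neq\emptyset$ some power of $U_\theta U_\theta^-$ contains a simple factor. For this we may assume that $G$ is simple. The group generated by $U_\theta$ and $U_\theta^-$ is normalised by these two groups and by their common Levi subgroup, so it equals $G$. By Baire's theorem, a power $\Sigma$ of $U_\theta U_\theta^-$ is a neighbourhood of the identity. As $A$ normalises $\Sigma$, it contains $N$ and $N^-$. A further power therefore contains $A$, by \eqref{Eq: SL2}, and contains the compact group $K$. Since $G=KAN$, the claim follows. There are finitely many $\theta$, so one exponent $k_0$ works for all of them.

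Now choose an unbounded sequence $g_n=c_na_nc_n'\in T$ with $c_n\to c$ and $c_n'\to c'$ in $K$, and with $a_n\in A^+$ of type $\theta\neq\emptyset$. For $u\in U_\theta$ and large $n$, \eqref{Eq: contraction} gives
$$c_nuc_n^{-1}=g_n\big(c_n'^{-1}a_n^{-1}ua_nc_n'\big)g_n^{-1}\in T^3.$$
So $cU_\theta c^{-1}\subset\overline{T^3}$. In the same way, $c'^{-1}U_\theta^-c'\subset\overline{T^3}$.

As $PP^-$ is dense, there is $t\in T$ with $c^{-1}tc'^{-1}=pp^-$ for some $p\in P$ and $p^-\in P^-$. For $x:=cp$ we have
$$xU_\theta x^{-1}=cU_\theta c^{-1}\subset\overline{T^3},\qquad xU_\theta^-x^{-1}=tc'^{-1}U_\theta^-c't^{-1}\subset\overline{T^5}.$$
Simple factors are normal, so $k_1=8k_0$ works.
\end{proof}

\begin{theorem}\label{Thm: semi-simple}
There is $k=k(G)$ with the following property. Let $\Lambda\subset G$ be symmetric, of positive upper density, and generating a Zariski-dense subgroup. Then there is a product $G'$ of simple factors of $G$ such that $G'\subset\overline{\Lambda^k}$ and the image of $\Lambda^{12r+6}$ in $G/G'$ is an approximate lattice.
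\end{theorem}

\begin{proof}
We use induction on the number of simple factors, the trivial group being obvious. Put $J:=18r+10$. If $\Lambda^J$ is uniformly discrete, take $G'=\{e\}$ and apply Theorem \ref{Thm: discrete}.

Otherwise, let $\exp(\mathbb RZ')$ be given by Proposition \ref{Prop: drift}. Let $H$ be the product of simple factors whose Lie algebra is the ideal generated by $Z'$. By \eqref{Eq: span} this ideal has a basis of vectors $\Ad(\lambda_i)Z'$ with $\lambda_i\in\Lambda^d$. The product of the corresponding one-parameter subgroups is an unbounded neighbourhood of the identity in $H$. It lies in the symmetric set $H\cap\overline{\Lambda^{d(4J+6d+8)}}$.

Apply Lemma \ref{Lem: generation} to $H$, for which there are finitely many possibilities. We find a simple factor $G_1\subset\overline{\Lambda^{k_2}}$, with $k_2$ depending only on $G$.

The image of $\Lambda$ in $G/G_1$ satisfies the hypotheses of the theorem. Let $G'$ be the preimage of the subgroup given by induction, and let $k_3$ be the corresponding exponent. Then
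$$G'\subset\overline{\Lambda^{k_3}G_1}\subset\overline{\Lambda^{k_2+k_3}}.$$
The rank of $G/G_1$ is smaller than $r$, so the image of $\Lambda^{12r+6}$ in $G/G'$ is an approximate lattice by Lemma \ref{Lem: facts}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: main} and Corollary \ref{Cor: arithmetic}]
If (1) fails, then $\Lambda$ generates a Zariski-dense subgroup by Lemma \ref{Lem: Borel}(2). In Theorem \ref{Thm: semi-simple}, the case $G'=G$ gives (2) and the case $G'=\{e\}$ gives (3). The three cases exclude one another by Lemmas \ref{Lem: facts}(1) and \ref{Lem: Borel}(1). The corollary follows from Theorem \ref{Thm: Hrushovski}.
\end{proof}

\section{Arithmeticity from finite sets}\label{Sec: finite}

A finite set is large at only one scale. We first show that the limit of a sequence of difference sets is large at infinitely many scales.

\begin{proposition}\label{Prop: limit}
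Let $V\ni e$ be open, $\delta>0$ and $R_n\to\infty$. Let $X_n\subset B_{R_n}$ be symmetric sets with $|X_n|\geq\delta\, m(B_{R_n})$ and $X_n^{72r+40}\cap V=\{e\}$. If $X_n^2\to\Xi$ in $\mathcal C(G)$, then $\Xi$ satisfies the hypotheses of Theorem \ref{Thm: discrete}.
\end{proposition}

\begin{proof}
The set $\Xi$ is symmetric and $\Xi^{36r+20}\cap V=\{e\}$, so $\Xi^{18r+10}$ is uniformly discrete.

By Lemma \ref{Lem: spheres} and Proposition \ref{Prop: measure}, a subsequence of the measures $a_n\nu_{X_n}$ converges to a $U_\theta$-invariant measure $\nu$ on $\mathcal C_V$. Moreover $\beta:=\nu\{Y:Y\cap C'\neq\emptyset\}>0$ for some symmetric bounded open set $C'$. By \eqref{Eq: intensity}, the intensity of $\nu$ is bounded by some $D$. Each $Y$ in the support of $\nu$ is a limit of translates of the sets $X_n$, so $Y^{-1}Y\subset\Xi$.

Take $u\in U_\theta$ non-trivial in each simple factor, so that $u^i\to\infty$. By Khintchine's recurrence theorem there are infinitely many $i$ for which $Y$ meets both $C'$ and $u^iC'$ with probability at least $\beta^2/2$. On this event, $Y$ contains a point $y\in C'$ with $y^{-1}u^i\in\Xi C'$. Hence
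$$\beta^2/2\leq D\,m\{y\in C':y^{-1}u^i\in\Xi C'\}=D\,m(C'u^i\cap\Xi C').$$
So $\Xi$ has positive upper density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: finite}]
Suppose that there are counter-examples $X_n\subset B_{R_n}$ with $R_n\to\infty$. We may assume that $V$ is open and that $X_n^2\to\Xi$. Put $q:=6r+3$. By Proposition \ref{Prop: limit} and Theorem \ref{Thm: discrete}, $\Lambda:=\Xi^{2q}$ is an approximate lattice. Let $\Gamma$ be the group it generates.

\emph{The relations of $\Gamma$ lift.} Let $\tilde G$ be the group of convergent sequences in $G$ modulo eventual equality, and let $\pi:\tilde G\to G$ be the limit map. Let $\tilde\Xi$ consist of the convergent sequences with $n$-th term in $X_n^2$. Then $\pi(\tilde\Xi)=\Xi$. Since $2(6q+2)=72r+40$, we have
$$\ker\pi\cap\tilde\Xi^{6q+2}=\{e\}.$$
The inclusion \eqref{Eq: Ruzsa} for $\Xi$ involves only relations of length $6q+2$, so it lifts to $\tilde\Xi$. Thus $\tilde\Lambda:=\tilde\Xi^{2q}$ is an approximate subgroup on which $\pi$ is injective. So each power of $\tilde\Lambda$ meets $\ker\pi$ in a finite set.

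Let $z=(z_n)\in\ker\pi\cap\langle\tilde\Lambda\rangle$. It has finitely many conjugates under $\tilde\Lambda$. So finitely many translates of the set $\tilde\Lambda_z$ of elements of $\tilde\Lambda^2$ commuting with $z$ cover $\tilde\Lambda$. By Lemmas \ref{Lem: facts}(1) and \ref{Lem: Borel}, $\pi(\tilde\Lambda_z)$ is an approximate lattice and generates a Zariski-dense subgroup. If $z_n\neq e$ for infinitely many $n$, then any limit point of $\log z_n/\|\log z_n\|$ is a non-zero vector fixed by this subgroup. This is impossible, so $z=e$. Hence $\pi$ restricts to an isomorphism $\langle\tilde\Lambda\rangle\to\Gamma$. Call its inverse $\rho$.

\emph{$\Gamma$ contains an arithmetic subgroup.} By Theorem \ref{Thm: Hrushovski}, $\Lambda$ is commensurable with a model set $\Lambda_W$ of an arithmetic scheme $(G,H,\Delta)$. Identify $\Delta$ with its image in $G$, and put $\Delta':=\Delta\cap\Gamma$. Then $\Lambda_W\subset F'\Delta'$ for some finite $F'\subset\Delta$. So the closure of the projection of $\Delta'$ to $H$ has non-empty interior. It equals $H$, because $H$ is connected. Therefore $\Delta=\Lambda_W\Delta'=F'\Delta'$, and $\Delta'$ is an arithmetic subgroup.

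\emph{Local rigidity.} The group $\Delta'$ is finitely presented. So for large $n$, the $n$-th coordinates of the images under $\rho$ of its generators define a homomorphism $\rho_n:\Delta'\to\langle X_n\rangle$. These homomorphisms converge to the inclusion $\Delta'\subset G$. As $r\geq2$, we have $H^1(\Delta',\mathfrak g)=0$ by \cite[Thm. IX.6.15]{Mar}. By Weil's criterion \cite[Thm. 6.7]{Rag}, every homomorphism close enough to the inclusion is conjugate to it. So for large $n$ the group $\langle X_n\rangle$ contains a conjugate of $\Delta'$, a contradiction.
\end{proof}

\section{Almost periods and cut-and-project schemes}\label{Sec: Bohr}

The density of $\Lambda_\epsilon(f)$ may tend to $0$ with $\epsilon$. The argument therefore depends on the fact that the exponent in Theorem \ref{Thm: main} is independent of the density.

\begin{proof}[Proof of Theorem \ref{Thm: Bohr}]
Write $\Lambda_\epsilon:=\Lambda_\epsilon(f)$. These sets are closed and symmetric, and $\Lambda_\epsilon\Lambda_{\epsilon'}\subset\Lambda_{\epsilon+\epsilon'}$.

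Assume (2). For $(\gamma,h)\in\Gamma$ we have $f(\gamma x)=F(x,h^{-1})$. By uniform continuity, $\Lambda_\epsilon$ contains a model set. So (1) follows from Lemmas \ref{Lem: facts}(4) and \ref{Lem: Borel}(1).

Assume (1), and take $k\geq12r+6$ as in Theorem \ref{Thm: main}. As $f$ is not constant, $\Lambda_{k\epsilon_0}\neq G$ for some $\epsilon_0>0$. For $\epsilon\leq\epsilon_0$ the set $\Lambda_\epsilon^k$ is then not dense, so it is an approximate lattice. Moreover
$$\Lambda_{\epsilon/k}^k\subset\Lambda_\epsilon\subset\Lambda_{\epsilon_0}^k.$$
By Lemma \ref{Lem: facts}(1) and (2), the sets $\Lambda_\epsilon$ with $\epsilon\leq\epsilon_0$ are pairwise commensurable approximate lattices.

Let $\Gamma_0$ be the countable group generated by $\Lambda_{\epsilon_0}$. Consider the finite intersections of sets $\gamma\Lambda_\epsilon\gamma^{-1}$ with $\gamma\in\Gamma_0$ and $\epsilon\leq\epsilon_0$. They form a basis of neighbourhoods of the identity for a group topology on $\Gamma_0$. Each $\gamma\Lambda_\epsilon\gamma^{-1}$ is commensurable with $\Lambda_{\epsilon_0}$. So $\Lambda_{\epsilon_0}$ is totally bounded, by Lemma \ref{Lem: facts}(5). As in the construction of good models \cite{MacGood}, the Hausdorff completion $H$ of $\Gamma_0$ is therefore a second countable locally compact group. Let $\tau:\Gamma_0\to H$ be the natural map. It has dense image, and each $\Lambda_\epsilon$ contains the preimage of a neighbourhood of the identity.

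The graph $\Gamma\subset G\times H$ of $\tau$ is discrete, because $\Lambda_{\epsilon_0}$ is. Let $\Lambda_{\epsilon_0}\mathcal F=G$ with $m(\mathcal F)<\infty$, and let $W$ be a compact neighbourhood of the identity in $H$. Then
$$G\times H=\Gamma\,(G\times W)=\Gamma\big(\mathcal F\times\overline{\tau(\Lambda_{\epsilon_0})}\,W\big).$$
So $\Gamma$ is a lattice and $(G,H,\Gamma)$ is a cut-and-project scheme.

Finally, put $F(g,\tau(\gamma)):=f(\gamma^{-1}g)$. If $\tau(\gamma^{-1}\gamma')$ is close enough to $e$, then $\gamma^{-1}\gamma'\in\Lambda_\epsilon$, and so $|f(\gamma^{-1}g)-f(\gamma'^{-1}g)|\leq\epsilon$ for all $g$. Hence $F$ is well defined and uniformly continuous on $G\times\tau(\Gamma_0)$. Its continuous extension to $G\times H$ satisfies (2).
\end{proof}

The condition on parabolic subgroups cannot be dropped. A non-constant continuous function on $P\backslash G$ has the co-compact group $P$ among its periods. But we have just seen that $\Lambda_\epsilon(f)$ is discrete for small $\epsilon$ whenever (2) holds.

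\section{Sharpness of the hypotheses}\label{Sec: examples}

No density tending to $0$, however slowly, suffices in Theorems \ref{Thm: main} and \ref{Thm: discrete}.

\begin{proposition}
Let $\delta(R)\to0$. There is a symmetric set $\Lambda$ that generates a lattice of $G$, satisfies $|\Lambda\cap B_R|\geq\delta(R)\,m(B_R)$ for arbitrarily large $R$, and has no power that is an approximate lattice.
\end{proposition}

\begin{proof}
Let $\Gamma_0$ be a co-compact lattice, generated by $\Gamma_0\cap B_{R_0}$. It is residually finite. Given $\Gamma_{n-1}$ and $R_{n-1}$, choose a finite index normal subgroup $\Gamma_n$ of $\Gamma_0$ contained in $\Gamma_{n-1}$ such that
$$[\Gamma_0:\Gamma_n]\geq n\,|\Gamma_0\cap B_{R_{n-1}}|^n.$$
As $\Gamma_n$ is co-compact, there is $R_n\geq R_{n-1}+1$ with $|\Gamma_n\cap B_{R_n}|\geq\delta(R_n)\,m(B_{R_n})$. Put $\Lambda:=\bigcup_n(\Gamma_n\cap B_{R_n})$.

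For $n\geq j$, the image of $\Lambda^j$ in $\Gamma_0/\Gamma_n$ has at most $[\Gamma_0:\Gamma_n]/n$ elements. So $\Lambda^j$ is not commensurable with $\Gamma_0$. By Lemma \ref{Lem: facts}(2), it is not an approximate lattice.
\end{proof}

The exponent $k$ in Theorem \ref{Thm: main} must depend on $G$. Let $\Lambda$ be the union of $P$ with representatives of the simple reflections and their inverses. This set is co-compact, generates $G$ and is not discrete. Its power $\Lambda^j$ lies in the union of the Bruhat cells of length at most $j$. Hence $k(G)$ is at least the length of the longest element of the Weyl group, which is $n(n-1)/2$ for $\PSL_n(\mathbb R)$.

Finally, the proof of Theorem \ref{Thm: finite} sees $X^2$ only near the identity. We do not know whether the conclusion extends to the whole set.

\begin{question}
In Theorem \ref{Thm: finite}, must $X$ itself be contained in an arithmetic model set, up to finitely many translates whose number depends only on $\delta$ and $V$?
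\end{question}

\end{document}
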